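\documentclass[11pt]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{Theorem}{Theorem}
\newtheorem*{Question}{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Furstenberg's theorem for real bases]{Furstenberg's theorem for $\beta$-transformations and maps of constant slope}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Furstenberg's theorem on $\times2,\times3$ invariant sets to arbitrary real bases. We prove that an infinite bounded set invariant under two piecewise affine maps of slopes $\pm\alpha$ and $\pm\beta$, where $\alpha,\beta>1$ are multiplicatively independent, is dense in some interval. The maps need not commute or be continuous, and the slopes may be transcendental. In particular, every orbit of the semigroup generated by two independent $\beta$-transformations is finite or dense. We also show that only finitely many of these orbits are finite, unless both bases are Pisot or Salem numbers generating the same field.
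\end{abstract}

\maketitle

\section{Introduction}

Expansions in a real base $\beta>1$ are generated by the $\beta$-transformation
$$T_\beta:[0,1)\to[0,1),\qquad T_\beta(x)=\beta x-\lfloor\beta x\rfloor .$$
By the work of R\'enyi \cite{Renyi} and Parry \cite{Parry}, it preserves exactly one absolutely continuous probability measure $\nu_\beta$, the \emph{R\'enyi-Parry measure}. We write $\alpha\nsim\beta$, and call $\alpha,\beta>1$ \emph{multiplicatively independent}, when $\log\alpha/\log\beta$ is irrational. A set $X$ is \emph{invariant} under a map $f$ if $f(X)\subset X$. One expects expansions in independent bases to have no common structure. The basic result of this kind is due to Furstenberg.

\begin{Theorem}[{\cite[Theorem IV.1]{Furstenberg}}]
Let $\alpha,\beta>1$ be integers with $\alpha\nsim\beta$. Then every infinite subset of $[0,1)$ invariant under $T_\alpha$ and $T_\beta$ is dense in $[0,1)$.
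\end{Theorem}

Berend extended this theorem to commuting toral endomorphisms \cite{Berend83} and to multiplication by algebraic numbers \cite{Berend87}. Some non-commuting pairs of continuous circle maps have been treated as well. Hochman \cite{Hochman} dealt with smooth conjugates of integer multiplications, Dayan, Ganguly and Weiss \cite{DGW} with their irrational translates, and Tong \cite{Tong} with generic pairs of smooth expanding maps.

For non-integer bases the maps are discontinuous even on the circle, and attention has centred on measures. Bertrand-Mathis \cite{BM} studied measures invariant under two such maps. Hochman and Shmerkin \cite[Corollary 1.11]{HS} considered a Pisot number $\alpha$ and a base $\beta\nsim\alpha$. They showed that a jointly invariant measure whose $T_\beta$-ergodic components have positive entropy equals both $\nu_\alpha$ and $\nu_\beta$. Huang and Wang \cite{HW} then found all pairs with $\nu_\alpha=\nu_\beta$, and Zhao \cite{Zhao} classified the common invariant measures for two special families of pairs. These results leave the following question unanswered.

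\begin{Question}
Does Furstenberg's theorem hold for all real bases $\alpha\nsim\beta$?
\end{Question}

We show that it does, and that it is a statement about slopes alone. Say that a map $f:\R\to\R$ has \emph{slope $\pm\alpha$} if there is a finite set $C$ such that on each component of $\R\setminus C$ the map $f$ is affine with derivative $\alpha$ or $-\alpha$. The values of $f$ on $C$ are arbitrary. After extension to $\R$, this class contains greedy, lazy, intermediate and negative $\beta$-transformations with arbitrary real digits, tent maps, and all their affine conjugates.

\begin{theorem}\label{main}
Let $\alpha,\beta>1$ be real numbers with $\alpha\nsim\beta$, and let $f$ and $g$ be maps of slopes $\pm\alpha$ and $\pm\beta$. If $X\subset\R$ is infinite, bounded and invariant under $f$ and $g$, then the closure of $X$ contains a non-degenerate interval.
\end{theorem}

Independence cannot be omitted, as the middle-third Cantor set shows for $T_3$ and $T_9$.

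The proof has two parts. The first shows that a nowhere dense jointly invariant set has dimension zero. It rests on the solution of Furstenberg's intersection conjecture by Shmerkin \cite{Shmerkin} and Wu \cite{Wu}, which we use in Shmerkin's form. The second part excludes dimension zero. Its starting point is Furstenberg's idea of expanding the distance between two nearby points of $X$ by the factors $\alpha^i\beta^j$. For general $f$ and $g$ this idea fails as it stands, since a discontinuity or a turning point may come between the two points while they are still very close. The main new step is to choose the order in which $f$ and $g$ are applied so that this never happens. We find such orders by using all the absolute values of the field $\Q(\alpha,\beta)$.

For $\beta$-transformations we can say more. The \emph{orbit} of $x$ means the set of its images under all finite compositions of $T_\alpha$ and $T_\beta$. Recall that an algebraic integer greater than $1$ is a \emph{Pisot number} if its other conjugates lie in the open unit disc, and a \emph{Salem number} if they lie in the closed disc and at least one lies on the circle.

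\begin{theorem}\label{beta}
Let $\alpha,\beta>1$ with $\alpha\nsim\beta$. Then every infinite subset of $[0,1)$ invariant under $T_\alpha$ and $T_\beta$ is dense in $[0,1)$, so every orbit is finite or dense. Let $P$ be the set of points with finite orbit.

{\rm(i)} If $\Q(\alpha)\ne\Q(\beta)$, then $P=\{0\}$.

{\rm(ii)} If $\alpha,\beta$ are Pisot numbers generating the same field $K$, then $P=K\cap[0,1)$.

{\rm(iii)} If $P$ is infinite, then $\Q(\alpha)=\Q(\beta)$ and each of $\alpha,\beta$ is a Pisot or Salem number.

{\rm(iv)} If $\{T_\alpha^kx:k\ge0\}$ is infinite, then $\{T_\alpha^iT_\beta^jT_\alpha^kx:i,j,k\ge0\}$ is already dense.
\end{theorem}

For example, every $x\neq0$ has a dense orbit in the bases $2$ and $\pi$, and all but finitely many $x$ do in the bases $2$ and $3/2$. Parts (ii) and (iii) are two-base analogues of Schmidt's theorems on periodic expansions \cite{Schmidt}.

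We record two consequences. For integer bases the first is contained in \cite{Hochman}.

\begin{corollary}
Let $f,g$ be as in Theorem \ref{main}. Let $X_1,X_2$ be infinite, bounded, nowhere dense sets invariant under $f$ and $g$, respectively. Then no affine map carries $X_1$ onto $X_2$.
\end{corollary}
\begin{proof}
If $\psi$ were such a map, then $X_1$ would be invariant under $f$ and $\psi^{-1}\circ g\circ\psi$.
\end{proof}

\begin{corollary}
Let $1<\alpha<\beta$ be non-integers with $\nu_\alpha=\nu_\beta$ and $\alpha\ne(1+\sqrt5)/2$. Then the orbit of $x\in[0,1)$ is finite if $x\in\Q(\alpha)$, and dense otherwise.
\end{corollary}
\begin{proof}
By \cite[Theorem 1.1 and Corollary 1.3]{HW}, $\alpha$ and $\beta=\alpha+1$ are multiplicatively independent quadratic Pisot numbers. So Theorem \ref{beta} (ii) applies.
\end{proof}

\section{Proof of Theorem \ref{main}}

We begin by removing the signs. After a translation, $X\subset(0,\infty)$. For $x>0$ put $f^*(x)=-f(x)$ where $f$ has derivative $-\alpha$, and $f^*(x)=f(x)$ elsewhere. Extend $f^*$ to an odd function, and define $g^*$ likewise. These maps have positive slopes and preserve $X\cup(-X)$, which is nowhere dense if $X$ is. So throughout this section we assume that
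$$f(x)=\alpha x+a(x),\qquad g(x)=\beta x+b(x),$$
where $a$ and $b$ are constant on each component of $\R\setminus C$, and $C\neq\emptyset$ is finite. We write $f^n(x)=\alpha^nx+a_n(x)$; each $a_n$ is a step function.

Let $N(X,r)$ be the least number of intervals of length $r$ that cover $X$, and let
$$\dim X=\limsup_{r\to0}\frac{\log N(X,r)}{\log(1/r)}$$
be the upper box dimension. When we cut intervals into pieces, points count as intervals.

The proof runs as follows. Propositions \ref{prop:less} and \ref{prop:intersection} reduce the theorem to the case $\dim X=0$. In that case Propositions \ref{prop:defect} and \ref{prop:paths} produce many compositions of $f$ and $g$ that avoid $C$. Applying them to two nearby points gives a contradiction.

The first two statements concern one map. Both use the familiar principle that short intervals grow faster than they are cut.

\begin{lemma}\label{lem:count}
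Let $X$ be bounded and $f$-invariant, and put $D_n=\{-\alpha^{-n}a_n(x):x\in X\}$. For every $\ep>0$, each interval of length $\alpha^{-n}$ contains $O(\alpha^{\ep n})$ points of $D_n$, and
$$\#D_n=O\big(\alpha^{\ep n}N(X,\alpha^{-n})\big).$$
\end{lemma}
\begin{proof}
Fix $k$ with $\alpha^{\ep k}\ge3$. Choose $\eta>0$ so that every interval of length at most $\eta$ splits into at most three intervals on which $a_1,\dots,a_k$ are constant. Start from an interval of length at most $\eta\alpha^{-n}$, and use this at the times $0,k,2k,\dots$ before $n$. The interval splits into at most $3^{\lceil n/k\rceil}\le3\alpha^{\ep n}$ intervals on which $a_n$ is constant. Hence $a_n$ takes $O(\alpha^{\ep n})$ values on any interval of length $O(\alpha^{-n})$. Both claims follow, because $|x+\alpha^{-n}a_n(x)|=\alpha^{-n}|f^n(x)|=O(\alpha^{-n})$ for $x\in X$.
\end{proof}

\begin{proposition}\label{prop:less}
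If $X$ is bounded, nowhere dense and $f$-invariant, then $\dim X<1$.
\end{proposition}
\begin{proof}
Replacing $f$ by an iterate, we may assume $\alpha>3$. Choose $\eta>0$ so that an interval $J$ with $|J|\le\eta$ contains at most one point of $C$. Call such an interval \emph{short} if $|J|\le\eta/\alpha$, and \emph{long} otherwise. As $X$ is bounded and nowhere dense, there is $\gamma>0$ such that each long $J$ contains an interval of length $\gamma|J|$ disjoint from $X$.

Cut a short $J$ into at most three intervals on which $a$ is constant. From a long $J$ remove the gap just described, and cut the rest into at most $M=4\lceil\alpha\rceil$ short intervals on which $a$ is constant. In both cases call the $f$-images of the pieces the \emph{children} of $J$. They have length at most $\eta$. For $0<t<1$, concavity gives
$$\sum_{J'\text{ child of }J}|J'|^t\le\max\big\{3^{1-t}\alpha^t,\ M^{1-t}(1-\gamma)^t\alpha^t\big\}\,|J|^t .$$
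For $t$ close to $1$ the maximum is at most some $\theta\in(3,\alpha)$.

Take as generation $0$ a finite cover of $X$ by intervals of length $\eta$. Let $p_n$ be the size of generation $n$, counted with multiplicity. The sum of $|J|^t$ over generation $n$ is $O(\theta^n)$, so this generation has $O(\theta^n)$ long members. Thus $p_{n+1}\le3p_n+O(\theta^n)$, and $p_n=O(\theta^n)$. Each member of generation $n$ is the image, under an affine branch of $f^n$, of an interval of length at most $\eta\alpha^{-n}$. These intervals cover $X$, since the $f$-orbit of a point of $X$ never enters a gap. Therefore $\dim X\le\log\theta/\log\alpha<1$.
\end{proof}

For a finite set $D\subset\R$ and $0<\lambda<1$, put
$$A(D,\lambda)=\Big\{\sum_{j\ge0}d_j\lambda^j:d_j\in D\Big\}.$$
Call $(D,\lambda)$ \emph{separated} if the sets $d+\lambda A(D,\lambda)$, $d\in D$, are pairwise disjoint. Then $A(D,\lambda)$ has dimension $s=\log\#D/\log(1/\lambda)$. Its \emph{natural measure} $\mu$, given by independent uniform digits, satisfies $\mu(B(x,r))\asymp r^s$ for $x\in A(D,\lambda)$ and $r\le1$. The only deep result we use is the following special case of a theorem of Shmerkin.

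\begin{Theorem}[{\cite[Theorem 7.2 and Lemma 1.7]{Shmerkin}}]
For $i=1,2$, let $\mu_i$ be the natural measure of a separated pair with ratio $\lambda_i$ and dimension $s_i$. If $\log\lambda_1/\log\lambda_2\notin\Q$, then $\mu_1*\mu_2$ has $L^q$ dimension $\min\{1,s_1+s_2\}$ for all $q>1$. Consequently, for each $\ep>0$,
\begin{equation}\label{eq:Shmerkin}
\sup_{t\in\R}\,(\mu_1*\mu_2)(B(t,r))=O\big(r^{\min\{1,s_1+s_2\}-\ep}\big)\quad\text{as }r\to0 .
\end{equation}
\end{Theorem}

The inverse branches of $f^n$ may overlap. The next lemma removes the overlaps at the cost of a summand of small dimension.

\begin{lemma}\label{lem:separate}
Let $X\ne\emptyset$ be bounded and $f$-invariant, let $\dim X<s<1$, and let $\ep>0$. Then there are $\lambda=\alpha^{-n}$ and finite sets $D,D'$ such that $(D,\lambda)$ is separated, $\#D\le\lambda^{-s}$, $\#D'\le\lambda^{-\ep}$, and
$$X\subset A(D,\lambda)+A(D',\lambda).$$
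\end{lemma}
\begin{proof}
Let $X\subset[-R,R]$ and $L=8R+3$, and take $n$ large. Since $X\subset D_n+\lambda X$, we have $X\subset A(D_n,\lambda)$. Also $D_n\subset[-2R,2R]$. By Lemma \ref{lem:count}, $\#D_n\le\lambda^{-s}$, and $D_n$ can be divided into $O(\lambda^{-\ep/2})$ classes whose points are at mutual distance at least $L\lambda$.

We build $D$ in rounds by translating points of $D_n$, keeping all mutual distances at least $L\lambda$. Let $G$ be the part of some class not yet used. Fix $d\in G$, and let $t$ be uniformly distributed in $[0,1]$. The probability that $d+t$ is closer than $L\lambda$ to a point already placed is at most $2L\lambda^{1-s}\le1/2$. So for some $t$ we can add $d+t$ to $D$ for at least half of the points $d\in G$. Each class is used up in $O(n)$ rounds.

Let $D'$ consist of the numbers $-t$ from all the rounds. Then $D_n\subset D+D'$, $\#D=\#D_n$, and $\#D'=O(n\lambda^{-\ep/2})\le\lambda^{-\ep}$. Finally, $A(D,\lambda)$ has diameter at most $(4R+1)/(1-\lambda)<L$, so $(D,\lambda)$ is separated.
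\end{proof}

\begin{proposition}\label{prop:intersection}
Let $X_1,X_2$ be non-empty bounded sets of dimension less than $1$, invariant under $f$ and $g$, respectively. Then
$$\dim(X_1\cap X_2)\le\max\{0,\ \dim X_1+\dim X_2-1\}.$$
\end{proposition}
\begin{proof}
We follow \cite[Lemma 1.8]{Shmerkin}. Fix a small $\ep>0$. By Lemma \ref{lem:separate}, $X_i\subset A_i+A_i'$, where $A_i$ comes from a separated pair of dimension $s_i\le\dim X_i+\ep$, and $N(A_i',r)=O(r^{-\ep})$. The two ratios are powers of $\alpha$ and of $\beta$. Let $\mu_i$ be the natural measure on $A_i$.

Cover $A_i'$ by $O(r^{-\ep})$ intervals of length $r$. For every $x\in X_1\cap X_2$ and $i=1,2$, there are a point $x_i\in A_i$ and a centre $t_i$ of one of these intervals with $|x-x_i-t_i|\le r$. Suppose that $m$ points $x$, at mutual distance at least $5r$, share the same pair $(t_1,t_2)$. The corresponding squares $B(x_1,r)\times B(x_2,r)$ are disjoint, and each has $\mu_1\times\mu_2$ measure $\asymp r^{s_1+s_2}$. They all lie in the strip
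$$\{(y_1,y_2):|y_1-y_2+t_1-t_2|\le4r\}.$$
Applying \eqref{eq:Shmerkin} to $\mu_1$ and the reflection of $\mu_2$, we get $m=O(r^{-\max\{0,s_1+s_2-1\}-\ep})$, uniformly in $(t_1,t_2)$. There are $O(r^{-2\ep})$ such pairs. Letting $r\to0$ and then $\ep\to0$ proves the claim.
\end{proof}

We will also use a standard fact. Let $\gamma_1,\gamma_2>1$ with $\gamma_1\nsim\gamma_2$, and let $\tau>0$. Then one can choose positive integers $p=p(\delta)$ and $q=q(\delta)$ with
\begin{equation}\label{eq:dense}
\tfrac12\le p/q\le2\qquad\text{and}\qquad\delta\gamma_1^p\gamma_2^q\to\tau\quad\text{as }\delta\to0^+.
\end{equation}
Indeed, $q$ may range over an interval of integers whose length tends to infinity, and along such intervals $q\log\gamma_2$ becomes dense modulo $\log\gamma_1$.

\medskip

From now until the end of Lemma \ref{lem:robust} we assume, aiming at a contradiction, that
\begin{equation}\label{eq:zero}
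X\text{ is infinite, bounded, invariant under $f$ and $g$, and }\dim X=0 .
\end{equation}

We make the maps continuous by the usual device of doubling points. Replace each $x\in\R$ by two \emph{germs} $x^-<x^+$, give the set of germs the order topology, and put $\pi(x^\pm)=x$. A basic neighbourhood of $x^+$ consists of $x^+$ and the germs over $(x,x+\eta)$, and similarly for $x^-$. The germs over a compact interval form a compact Hausdorff space. Step functions extend by one-sided limits to locally constant functions of germs. The formulas
$$f(x^\pm)=\big(\alpha x+a(x^\pm)\big)^\pm,\qquad g(x^\pm)=\big(\beta x+b(x^\pm)\big)^\pm$$
define continuous finite-to-one maps. Over $\R\setminus C$ they project to the original maps.

Let $\widehat X$ consist of the germs $x^+$ such that $X$ accumulates at $x$ from the right, and the germs $x^-$ such that $X$ accumulates at $x$ from the left. It is non-empty, compact and invariant under $f$ and $g$. Fix a minimal non-empty compact $Y\subset\widehat X$ invariant under both maps, and put $Z=\pi(Y)$. Then $Z$ is a compact subset of $\overline X$, and $f$ and $g$ map $Z\setminus C$ into $Z$.

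\begin{lemma}\label{lem:minimal}
The set $Y$ is infinite. If $S\subset Y$ is infinite and $f\xi,g\xi\in S$ for all but finitely many $\xi\in S$, then every point of $Y$ is an accumulation point of $S$. In particular, $Z$ has no isolated points.
\end{lemma}
\begin{proof}
Suppose that $Y$ is finite. Choose $\eta>0$ so that $x\pm\delta\notin C$ whenever $x\in Z$ and $0<\delta<\eta$. Let $\Delta$ be the set of $\delta\in(0,\eta)$ such that $x+\delta\in X$ for some $x^+\in Y$, or $x-\delta\in X$ for some $x^-\in Y$. Then $\inf\Delta=0$. Moreover, if $\delta\in\Delta$ and $\delta\alpha^p\beta^q<\eta$ with $p,q\ge0$, then $\delta\alpha^p\beta^q\in\Delta$. By \eqref{eq:dense}, $\Delta$ is dense in $(0,\eta)$. But $\Delta$ is covered by finitely many isometric copies of $X$, contrary to \eqref{eq:zero}.

The accumulation points of $S$ form a non-empty compact set. It is invariant because $f$ and $g$ are continuous and finite-to-one, so it equals $Y$. For the last claim take $S=Y$.
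\end{proof}

We now bring in arithmetic. Put $K=\Q(\alpha,\beta)$. If $K$ is a number field, let $v$ run over all its places. Otherwise we may assume that $\alpha$ is transcendental. Then $K$ is a finite extension of a rational function field $F(\alpha)$, where $F=\Q$ if $\beta$ is algebraic over $\Q(\alpha)$, and $F=\Q(\beta)$ if not. In this case let $v$ run over the places of $K$ trivial on $F$; all of them are non-archimedean.

In both cases we can choose absolute values $|\cdot|_v$ satisfying the triangle inequality and the product formula: for $x\in K^\times$ we have $|x|_v=1$ for all but finitely many $v$, and $\prod_v|x|_v=1$. Only finitely many places are archimedean, and there is a place $v_0$ with $|\alpha|_{v_0}>1$. Call $v$ \emph{expanding} if $|\alpha|_v>1$ or $|\beta|_v>1$. There are finitely many expanding places.

Let $V\subset\R$ be the finite-dimensional $K$-vector space spanned by $C$ and the values of $a$ and $b$. Each of $f(x),g(x)$ lies in $V$ if and only if $x$ does, and the same is true for germs over $V$. Fix a basis of $V$. Let $\|x\|_v$ be the largest $v$-absolute value of the coordinates of $x\in V$, and let $V_v$ be the completion of $V$ in this norm. Then
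\begin{equation}\label{eq:product}
\prod_v\|x\|_v\ge1\qquad\text{for }x\in V\setminus\{0\}.
\end{equation}
Call an expanding place $v$ \emph{coherent} if there is a bounded function $\varphi_v:Y\to V_v$ with
\begin{equation}\label{eq:coherent}
\varphi_v\circ f=\alpha\varphi_v+a\qquad\text{and}\qquad\varphi_v\circ g=\beta\varphi_v+b .
\end{equation}
Each of these equations has a bounded solution when its own slope has absolute value greater than $1$ at $v$. Coherence asks for one function that solves both.

\begin{lemma}\label{lem:coherent}
Let $v$ be expanding. Suppose that some infinite set $S\subset Z\cap V$ is bounded in $\|\cdot\|_v$, and that $f$ and $g$ map $S\setminus C$ into $S$. Then $v$ is coherent.
\end{lemma}
\begin{proof}
By symmetry assume $|\alpha|_v>1$. The series
$$\varphi(\xi)=-\sum_{n\ge0}\alpha^{-n-1}a(f^n\xi)$$
defines a bounded continuous function $Y\to V_v$ satisfying the first equation in \eqref{eq:coherent}. Let $\widehat S=Y\cap\pi^{-1}(S)$. For $\xi\in\widehat S$ we have
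$$\pi\xi-\varphi(\xi)=\alpha^{-n}\big(\pi f^n\xi-\varphi(f^n\xi)\big).$$
For fixed $n$, all but finitely many $\xi\in\widehat S$ satisfy $g\xi,f^n\xi,f^ng\xi\in\widehat S$. For these $\xi$ the vector
$$\varphi(g\xi)-\beta\varphi(\xi)-b(\xi)=\big(\varphi(g\xi)-\pi g\xi\big)-\beta\big(\varphi(\xi)-\pi\xi\big)$$
has norm $O(|\alpha|_v^{-n})$, with a constant independent of $n$ and $\xi$. The left side is continuous on $Y$. By Lemma \ref{lem:minimal} it obeys the same bound on all of $Y$. Letting $n\to\infty$ gives the second equation.
\end{proof}

The next proof uses the product formula in the manner of Garsia's separation lemma \cite{Garsia}.

\begin{proposition}\label{prop:defect}
Suppose that all expanding places are coherent. Then for each $\xi\in Y$ with $\pi\xi\in V$ there is an expanding $v$ with $\pi\xi\ne\varphi_v(\xi)$.
\end{proposition}
\begin{proof}
Suppose this fails for $\xi$. By \eqref{eq:coherent}, $\pi\zeta=\varphi_v(\zeta)$ for every expanding $v$ and every $\zeta$ in the orbit of $\xi$ under $f$ and $g$. So the projection of the whole orbit is bounded at each expanding place.

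The orbit is infinite, since $Y$ is minimal and infinite. Let $O_n$ be the set of germs reached from $\xi$ in at most $n$ steps. Then $\#O_n>n$ and $\#\pi(O_n)\ge n/2$. At a non-expanding archimedean place, $\|\pi\zeta\|_v=O(n)$ for $\zeta\in O_n$. At a non-expanding non-archimedean place, $\|\pi\zeta\|_v$ is at most the largest of the norms of $\pi\xi$ and of the values of $a$ and $b$. This bound is at most $1$ for all but finitely many $v$.

Let $\zeta,\zeta'\in O_n$ satisfy $\pi\zeta\ne\pi\zeta'$ and $a_k(\zeta)=a_k(\zeta')$. Then
$$\|\pi\zeta-\pi\zeta'\|_{v_0}=|\alpha|_{v_0}^{-k}\,\|\pi f^k\zeta-\pi f^k\zeta'\|_{v_0}=O\big(|\alpha|_{v_0}^{-k}\big).$$
By \eqref{eq:product}, $|\alpha|_{v_0}^k=O(n^d)$, where $d$ is the number of archimedean places. So there is a constant $M$ such that, for large $n$ and $k=\lceil M\log n\rceil$, the function $a_k$ takes at least $n/2$ values on $Y$. Since $Y\subset\widehat X$, it takes all these values on $X$. Thus $\#D_k$ grows exponentially along a sequence of $k$. By Lemma \ref{lem:count} this gives $\dim X>0$, contrary to \eqref{eq:zero}.
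\end{proof}

A \emph{word} $w$ is a finite sequence of the maps $f$ and $g$, to be applied in turn. If it contains $f$ exactly $i$ times and $g$ exactly $j$ times, we put $\iota(w)=(i,j)$ and $s(w)=\alpha^i\beta^j$. The \emph{path} of $w$ from $x$ is the sequence of successive images, including $x$ and the endpoint $wx$. Up to and including its first visit to $C$, the path from $x$ is the projection of the path from either germ over $x$. We give $\Z^2$ the $\ell^1$ norm.

The following proposition is the key step.

\begin{proposition}\label{prop:paths}
There are a finite set $E\supset C$, a constant $B_0$, and linearly independent vectors $u_1,u_2\in\Z_{\ge0}^2$ with the following property. For all $x\in Z\setminus E$, $i\in\{1,2\}$ and $k\ge1$, there is a word $w$ with
\begin{equation}\label{eq:error}
|\iota(w)-ku_i|\le B_0
\end{equation}
whose path from $x$ avoids $C$ and ends outside $E$.
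\end{proposition}
\begin{proof}
\emph{Case 1: all expanding places are coherent.} Put $m=2\#C$. Let $E$ be the finite set of real points from which the path of some word of length at most $m$ meets $C$. Take $u_1=(1,0)$ and $u_2=(0,1)$. By symmetry it suffices to treat $i=1$.

Let $x\in Z\setminus E$, choose $\xi\in Y$ over $x$, and put
$$H=\{\iota(w):\pi(w\xi)\in C\}.$$
We claim that $\#H\le m$. If $x\notin V$, then $H$ is empty, so let $x\in V$. For germs $\zeta\in Y$ over $V$, put $e(\zeta)=(\pi\zeta-\varphi_v(\zeta))_v$, where $v$ runs over the expanding places. Then $e(w\xi)=s(w)e(\xi)$ by \eqref{eq:coherent}, and $e(\xi)\ne0$ by Proposition \ref{prop:defect}. Hence $w\xi=w'\xi$ implies $s(w)=s(w')$, and so $\iota(w)=\iota(w')$ because $\alpha\nsim\beta$. There are only $m$ germs over $C$, and the claim follows.

We can therefore choose $j\in\{0,\dots,m\}$ that is not the second coordinate of a point of $H$. We can also choose an integer $k'\in[k,k+m(m+1)]$ such that no point of $H$ has first coordinate in $[k',k'+m]$. Apply $g$ to $x$ exactly $j$ times, and then $f$ exactly $k'$ times. The first part of this path avoids $C$ because $x\notin E$, and the second part does by the choice of $j$. By the choice of $k'$, no continuation of length at most $m$ meets $C$. So the endpoint is outside $E$, and \eqref{eq:error} holds with $B_0=m(m+2)$.

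\smallskip
\emph{Case 2: some expanding place $v$ is not coherent.} By symmetry assume $|\alpha|_v>1$. Choose $\rho>\max_{c\in C}\|c\|_v$ so large that
\begin{equation}\label{eq:escape}
\|f(x)\|_v>\|x\|_v\qquad\text{whenever }x\in V\text{ and }\|x\|_v\ge\rho .
\end{equation}
For $x\in Z$, let $O(x)\subset Z$ be the set of endpoints of those paths from $x$ which avoid $C$ except possibly at their last point. Put $E_0=\{x\in Z:O(x)\text{ is finite}\}$ and $E=E_0\cup C$.

The $f$-orbit of a point $x\in E_0$ either meets $C$ or is eventually periodic. In both cases $x\in V$, and then $\|x\|_v<\rho$ by \eqref{eq:escape}. Also, $f$ and $g$ map $E_0\setminus C$ into $E_0$. Since $v$ is not coherent, Lemma \ref{lem:coherent} shows that $E_0$ is finite. So $E$ is a finite subset of $V$, all of whose points have norm less than $\rho$.

Choose $r\ge1$ with $|\alpha^r\beta|_v>1$. Let $h_1=f$ and $h_2=f^r\circ g$, regarded as words, and put $u_i=\iota(h_i)$. Both words have $|s(h_i)|_v>1$. Hence there is $\rho'\ge\rho$ such that the path of any power of $h_i$ from any $y\in V$ with $\|y\|_v\ge\rho'$ consists of points of norm at least $\rho$. Such a path avoids $E$.

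Let $Q$ be the finite set of $p\in Z\setminus E$ with $f(p)\in E$ or $g(p)\in E$. For $p\in Q$, the set $O(p)$ is an infinite subset of $Z\cap V$, and $f$ and $g$ map $O(p)\setminus C$ into $O(p)$. By Lemma \ref{lem:coherent} again, $O(p)$ is unbounded in $\|\cdot\|_v$. So we can fix a word $w_p$ whose path from $p$ avoids $C$ and ends at a point of norm at least $\rho'$.

Now let $x\in Z\setminus E$. If the path of $h_i^k$ from $x$ avoids $E$, take $w=h_i^k$. Otherwise follow this path up to the point $p\in Q$ just before its first visit to $E$. Suppose that $k_0$ complete copies of $h_i$ have been used by then. Continue with $w_p$, and then with $h_i^{k-k_0}$. The resulting path avoids $C$ and ends outside $E$. It satisfies \eqref{eq:error} with $B_0$ equal to $r+1$ plus the greatest length of a word $w_p$.
\end{proof}

Expansion turns this into a statement with a uniform margin.

\begin{lemma}\label{lem:robust}
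Fix $k\ge1$. The following holds for all sufficiently small $\eta>0$. If $x\in Z$, $\dist(x,E)\ge\eta$ and $i\in\{1,2\}$, then there is a word $w$ satisfying \eqref{eq:error} such that its path from $x$ stays at distance at least $\eta$ from $C$, and $\dist(wx,E)\ge\eta$.
\end{lemma}
\begin{proof}
Suppose the conclusion fails for points $x_n$ and numbers $\eta_n\to0$. We may assume that $i$ is fixed and that $x_n\to x\in Z$. If $x\notin E$, take the word given by Proposition \ref{prop:paths} for $x$. The maps are continuous along its path, so this word also works for $x_n$ when $n$ is large.

If $x\in E$, we may assume that $x_n=x\pm\delta_n$ with a fixed sign, where $\delta_n\ge\eta_n$. Take any word $w$ with $\iota(w)=ku_i$. For each initial segment $w'$ of $w$ and all large $n$,
$$w'x_n=z\pm s(w')\delta_n,\qquad\text{where }z=\pi(w'x^\pm).$$
If $z\in E$, then for large $n$ the distance of this point from $E$ is $s(w')\delta_n\ge\eta_n$. If $z\notin E$, the distance has a positive limit. So $w$ works for $x_n$ when $n$ is large. In both cases we have a contradiction.
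\end{proof}

We now have everything needed for the main theorem.

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $X$ is nowhere dense. Proposition \ref{prop:less} gives $\dim X<1$. Proposition \ref{prop:intersection} with $X_1=X_2=X$ gives $\dim X\le\max\{0,2\dim X-1\}$. So $\dim X=0$, and \eqref{eq:zero} holds.

Put $U_i=ku_i$, where $k$ is so large that every vector of norm at most $B_0$ has coordinates in $[-0.1,0.1]$ in the basis $U_1,U_2$. Let $\gamma_i$ be the value of $s(w)$ when $\iota(w)=U_i$. Then $\gamma_1,\gamma_2>1$ and $\gamma_1\nsim\gamma_2$. Fix $x\in Z\setminus E$, and fix $\eta\le\dist(x,E)$ as in Lemma \ref{lem:robust}. Call a word \emph{safe} if its path from $x$ stays at distance at least $\eta$ from $C$.

We claim that there is a finite set $\Lambda\subset(0,\infty)$ such that for all $p,q\in\N$ with $\frac12\le p/q\le2$, some safe word $w$ satisfies
\begin{equation}\label{eq:safe}
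s(w)\in\Lambda\,\gamma_1^p\gamma_2^q .
\end{equation}
We build $w$ by concatenating words from Lemma \ref{lem:robust}, starting with the empty word. At each stage write $pU_1+qU_2-\iota(w)=t_1U_1+t_2U_2$. If $t_1+t_2\le0$, stop. Otherwise apply the lemma at the current endpoint, with an index $i$ for which $t_i$ is largest.

Each step lowers $t_1+t_2$ by an amount in $[0.8,1.2]$. So the process stops, and it takes at least $(p+q)/1.2$ steps. Each step also replaces $|t_1-t_2|$ by at most $\max\{|t_1-t_2|-0.8,\,1.2\}$. Since $|p-q|\le(p+q)/3$, we end with $|t_1\pm t_2|\le1.2$. Thus the integer vector $pU_1+qU_2-\iota(w)$ lies in a fixed finite set, which proves the claim.

Let $0<\tau<\eta/\max\Lambda$. By Lemma \ref{lem:minimal} there are $x_n\in Z$ with $0<\delta_n=|x_n-x|\to0$. By \eqref{eq:dense} and \eqref{eq:safe}, after passing to a subsequence, there are safe words $w_n$ and $\kappa\in\Lambda$ with
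$$s(w_n)\delta_n\to\kappa\tau<\eta .$$
For large $n$, induction along $w_n$ shows that the paths from $x$ and $x_n$ stay less than $\eta$ apart, and so visit the same components of $\R\setminus C$. Hence $w_nx,w_nx_n\in Z$ and $|w_nx_n-w_nx|=s(w_n)\delta_n$. As $Z$ is compact, $\kappa\tau\in Z-Z$.

We have shown that finitely many dilates of $Z-Z$ cover an interval. Therefore
$$1=\dim(Z-Z)\le2\dim Z\le2\dim X=0 .$$
This contradiction proves the theorem.
\end{proof}

\section{Proof of Theorem \ref{beta}}

Extend $T_\alpha$ and $T_\beta$ to $\R$ by $x\mapsto\alpha x$ and $x\mapsto\beta x$ outside $[0,1)$, so that the results of Section 2 apply. We keep the field $K$ and its places from that section.

\begin{lemma}\label{lem:onto}
If a $T_\beta$-invariant set $X\subset[0,1)$ is dense in some open interval, then it is dense in $[0,1)$.
\end{lemma}
\begin{proof}
The images of the interval grow by the factor $\beta$ until one of them contains a discontinuity of $T_\beta$. So $X$ is dense in some $(0,\ep)$, and hence in $(0,\min\{1,\beta^n\ep\})$ for all $n$.
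\end{proof}

Theorem \ref{main} and Lemma \ref{lem:onto} give the first assertion of Theorem \ref{beta}. Part (iii) rests on the next proposition.

\begin{proposition}\label{prop:arithmetic}
If $P$ is infinite, then every expanding place of $K$ is the archimedean place given by the inclusion $K\subset\R$.
\end{proposition}
\begin{proof}
The set $P$ is invariant, so it is dense in $[0,1)$. Let $v$ be expanding, say $|\alpha|_v>1$, and let $K_v$ be the completion. The series
$$\varphi(x)=\sum_{n\ge0}\alpha^{-n-1}\lfloor\alpha T_\alpha^nx\rfloor$$
converges uniformly in $K_v$ and defines a right continuous function on $[0,1)$. For $x\in P$ we have $x\in K$ and $\alpha^{-n}T_\alpha^nx\to0$ in $K_v$, so $\varphi(x)=x$. Hence
\begin{equation}\label{eq:both}
\varphi(T_\alpha x)=\alpha\varphi(x)-\lfloor\alpha x\rfloor,\qquad\varphi(T_\beta x)=\beta\varphi(x)-\lfloor\beta x\rfloor
\end{equation}
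on $P$. By right continuity these identities hold on all of $[0,1)$.

Let $\Gamma=\{\alpha^i\beta^j:i,j\in\Z\}$, a dense subgroup of $\R_{>0}$. The first branches in \eqref{eq:both} show that $\varphi(\gamma x)=\gamma\varphi(x)$ whenever $\gamma\in\Gamma$ and $x,\gamma x\in(0,1)$. Since $\varphi(1/\alpha)=1/\alpha$, we get $\varphi(\gamma)=\gamma$ for $\gamma\in\Gamma\cap(0,1)$. Right continuity at $1/\alpha$ now shows that the inclusion $\Gamma\to K_v^\times$ is continuous from the right at $1$. By taking inverses it is continuous from the left too. It therefore extends to a non-trivial continuous homomorphism $\chi:\R_{>0}\to K_v^\times$, and $\varphi=\chi$ on $(0,1)$.

A non-archimedean field is totally disconnected, so $v$ must be archimedean. Thus $v$ is given by an embedding $\sigma:K\to\mathbb C$, and $\chi(x)=x^z$ for some complex $z\ne0$. Take $x=(1+u)/\alpha$ in the first identity of \eqref{eq:both}. This gives
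$$u^z=(1+u)^z-1\qquad\text{for small }u>0 .$$
So $u^{z-1}$ has the non-zero limit $z$ as $u\to0^+$, which forces $z=1$. Hence $\sigma$ fixes $\alpha$ and $\beta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{beta}]
It remains to prove (i)--(iv).

(i) A point with finite $T_\alpha$-orbit lies in $\Q(\alpha)$. If $0\ne x\in P$, then both $x$ and $\beta x-\lfloor\beta x\rfloor$ lie in $\Q(\alpha)$, so $\beta\in\Q(\alpha)$. By symmetry $\Q(\alpha)=\Q(\beta)$.

(ii) We argue as in \cite{Schmidt}. Let $x\in K\cap[0,1)$, and choose $q\in\N$ so that $qx$ is an algebraic integer. Then $qy$ is an algebraic integer of $K$ for every $y$ in the orbit of $x$. Every embedding of $K$ other than the inclusion sends $\alpha$ and $\beta$ into the open unit disc. So all conjugates of these points $y$ are uniformly bounded, and the orbit is finite. The inclusion $P\subset K$ was noted in (i).

(iii) The fields coincide by (i). Since expanding places exist, Proposition \ref{prop:arithmetic} shows that $K$ is a number field. No non-archimedean place is expanding, so $\alpha$ and $\beta$ are algebraic integers. No other embedding is expanding, so their other conjugates have modulus at most $1$.

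(iv) Put $X_0=\{T_\alpha^kx:k\ge0\}$, $X_1=\bigcup_{j\ge0}T_\beta^jX_0$ and $X_2=\bigcup_{i\ge0}T_\alpha^iX_1$. If $X_1$ contains arbitrarily small $\delta>0$, then $X_2$ contains all the numbers $\delta\alpha^i\beta^j<1$ with $i,j\ge0$. It is then dense by \eqref{eq:dense}.

Otherwise $X_0$ does not accumulate from the right at a discontinuity of $T_\alpha$, and $X_1$ does not accumulate from the right at a discontinuity of $T_\beta$. Let $Z_0\subset Z_1\subset(0,1]$ be their sets of accumulation points. These are invariant under the left continuous versions of $T_\alpha$ and $T_\beta$, respectively. Moreover, for some $\eta>0$, these maps multiply all distances less than $\eta$ in $Z_0$ by $\alpha$, and in $Z_1$ by $\beta$.

The set $Z_0$ is infinite. Indeed, if it were finite, then $\dist(T_\alpha^kx,Z_0)$ would be positive and multiplied by $\alpha$ at each step for all large $k$, although it tends to $0$. So $Z_0$ contains pairs at arbitrarily small distances $\delta>0$. For these, $\delta\alpha^k\beta^j\in Z_1-Z_1$ whenever $k,j\ge0$ and this number is less than $\eta$. By \eqref{eq:dense}, $[0,\eta]\subset Z_1-Z_1$, and hence $\dim X_1\ge1/2$.

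If $X_2$ were nowhere dense, Proposition \ref{prop:less} would give $\dim X_1\le\dim X_2<1$. As $X_1\subset X_2$, Proposition \ref{prop:intersection} would then give
$$\dim X_1\le\max\{0,\ \dim X_1+\dim X_2-1\}<\dim X_1 .$$
So $X_2$ is dense in some interval, and by Lemma \ref{lem:onto} it is dense in $[0,1)$.
\end{proof}

\end{document}
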